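\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Return probabilities on flat tori\\ and a sharp reverse Minkowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If every sublattice of a lattice of rank $n$ has determinant at least $1$, then its theta function is bounded by that of $\Z^n$ after a universal rescaling. This gives the reverse Minkowski theorem with a Gaussian parameter of the optimal order $\sqrt{\log n}$, in place of $\log n$. We deduce that Minkowski's lower bound for the number of lattice points in a symmetric convex body, optimized over sublattices, is accurate to within $e^{O(n)}$. We also obtain a dimension-free diffusive lower bound for Brownian motion on stable flat tori, valid up to the diameter, and show that its analogue fails for Cayley graphs of large degree.
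\end{abstract}

\section{Introduction}
For a lattice $\Lambda$ of rank $n$ in a Euclidean space and $t>0$, put
\[
\Theta_\Lambda(t):=\sum_{w\in\Lambda}e^{-\pi t|w|^2}.
\]
Call $\Lambda$ \emph{sparse} if $\det\Lambda'\ge1$ for every sublattice $\Lambda'\subset\Lambda$, where $\det\Lambda'$ is the covolume of $\Lambda'$ in its span. Minkowski's theorem produces many short vectors from a sublattice of small determinant. A reverse Minkowski theorem says that a sparse lattice has few short vectors.

The basic sparse lattice is $\Z^n$. Since $\Theta_{\Z^n}(t)\ge1+2ne^{-\pi t}$, one needs $t$ of order $\log n$ to have $\Theta_{\Z^n}(t)\le3/2$. Dadush conjectured that a power of $\log n$ suffices for all sparse lattices (see \cite{DR}). Regev and Stephens-Davidowitz \cite{RS} proved this in the form
\[
\Theta_\Lambda(s^2)\le 3/2\qquad\text{for }s=10(\log n+2)\,.
\]
Their theorem underlies the work of Reis and Rothvoss on integer programming \cite{RR}. They asked whether $\Z^n$ is the extremal sparse lattice, and confirmed this for very small and very large $t$. Nearly tight bounds are also known for integral lattices \cite{RSint}, and $\Z^n$ is extremal for the Epstein zeta function in its range of convergence \cite{ERS}. As far as we know, the right order of $s$ has not been determined.

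\begin{question}\label{q:sharp}
Does $\Theta_\Lambda(s^2)\le3/2$ hold for all sparse lattices of rank $n$ with $s=O(\sqrt{\log n}\,)$?
\end{question}

The answer is yes. More is true: $\Z^n$ is extremal at every scale, up to a universal dilation. Throughout, $C$ denotes a universal constant that may change between statements, and $a\lesssim b$ stands for $a\le Cb$.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that for every sparse lattice $\Lambda$ of rank $n$,
\begin{equation}\label{eq:main}
\forall t>0\qquad \Theta_\Lambda(Ct)\le\Theta_{\Z^n}(t)\,.
\end{equation}
In particular, $\Theta_\Lambda(s^2)\le3/2$ for some $s\lesssim\sqrt{\log 2n}$.
\end{theorem}

We do not obtain $C=1$, so the exact extremality of $\Z^n$ remains open (see Remark~\ref{rmk:constant}).

Write $N_\Lambda(r)$ for the number of vectors of length at most $r$ in $\Lambda$. The bound of \cite{RS} quoted above gives $\log N_\Lambda(r)\lesssim r^2\log^2 2n$ for sparse $\Lambda$ and $r\ge1$. The following estimates are attained by $\Z^n$, apart from the constants.

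\begin{corollary}\label{cor:count}
Let $\Lambda$ be sparse of rank $n$. Then $\log N_\Lambda(r)\lesssim r^2\log(2n/r^2)$ for $1\le r\le\sqrt n$, and $N_\Lambda(r)\le(Cr/\sqrt n\,)^n$ for $r\ge\sqrt n$.
\end{corollary}

There is also a version for arbitrary lattices and norms. Below, the volume is taken in the span of $\Lambda'$, and $\Lambda'=\{0\}$ contributes $1$ to the maximum.

\begin{corollary}\label{cor:convex}
Let $\Lambda\subset\R^n$ be a lattice of rank $n$, let $K=-K$ be a convex body, and put
$\mu:=\max_{\Lambda'\subset\Lambda}\vol(K\cap\spn\Lambda')/\det\Lambda'$. Then
\[
2^{-n}\mu\le|\Lambda\cap K|\le C^n\mu\,.
\]
\end{corollary}

We treat $\Theta_\Lambda(t)$ as a return probability. Let $\Lambda\subset\R^n$ have rank $n$, let $\Lambda^*$ be its dual, and let $(B_t)$ be Brownian motion on the torus $\T:=\R^n/\Lambda^*$, started at $o$, with variance $t/2\pi$ in each coordinate. If $p_t$ is the density of $B_t$ with respect to the uniform probability measure, then $p_t(o)=\Theta_\Lambda(t)$.

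Our argument has parallels with the work of Lyons, Peres, Sun and Zheng \cite{LPSZ} on occupation times in Cayley graphs. They convert volume into decay of return probabilities by the spectral embedding of \cite{LOG}, insert a volume estimate with uniform constants, and cover the early times by a diffusive estimate. In our setting, we need constants free of the dimension. The new step is a differential inequality for the \emph{logarithm} of the return probability: for an extremal lattice that does not split into smaller ones,
\[
\log p_t(o)\lesssim-\frac{d}{dt}\log p_t(o)\,.
\]
Thus $\log p_t(o)$, which is $O(n)$ at time $1$, becomes small by time $O(\log n)$. The passage to extremal lattices is due to Shapira and Weiss \cite{SW} and to \cite{RS}. We also use a correlation inequality from \cite{RSineq} and the solution of the slicing problem by Klartag and Lehec \cite{KL}, which builds on \cite{Guan}.

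Let $t_1$ and $t_\infty$ be the first times at which $\|p_t-1\|_1\le1/2$ and $\|p_t-1\|_\infty\le1/2$, respectively. Saloff-Coste asked whether such mixing times are comparable uniformly in the dimension (see \cite{DR}). Together, \cite{DR} and \cite{RS} give $t_\infty\lesssim t_1\log^2 2n$. We remove one of the two logarithms.

\begin{corollary}\label{cor:mixing}
Let $\delta$ be the minimum of $(\det\Lambda')^{1/\rank\Lambda'}$ over the nonzero sublattices of $\Lambda$. Then
$\delta^{-2}\lesssim t_1\le t_\infty\lesssim\delta^{-2}\log 2n$.
\end{corollary}

A sparse lattice of determinant $1$ is called \emph{stable}. For such lattices, Brownian motion escapes diffusively until its distance from $o$ is comparable to the diameter.

\begin{corollary}\label{cor:escape}
If $\Lambda$ is stable, then $\diam\T\lesssim\sqrt n$, and for all $t,\epsilon>0$,
\[
\P\Bigl[\dist(o,B_t)\le\epsilon\sqrt{n\min\{t,1\}}\,\Bigr]\le(C\epsilon)^n\,.
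\]
\end{corollary}

For simple random walk $S$ on a finite transitive graph of degree $d$ and diameter $D$, Lee and Peres \cite{LP} proved that $\E[\dist(o,S_t)^2]\gtrsim t/d$ up to the relaxation time. The analogue of Corollary~\ref{cor:escape} would be $\E[\dist(o,S_t)^2]\gtrsim\min\{t/d,D^2\}$ for all $t$. This is false.

\begin{theorem}\label{thm:cayley}
There is a universal $r_0$ with the following property. For every integer $M\ge1$, there is a finite Cayley graph, of some degree $d$ and of diameter at least $M$, on which
\[
\forall t\le Md\qquad\E\bigl[\dist(o,S_t)^2\bigr]\le r_0^2+1\,.
\]
\end{theorem}

\begin{remark}
In these graphs $d$ is far larger than $D^2$. They therefore do not decide the conjecture of \cite{LP} that the diffusive bound persists up to times of order $D^2$.
\end{remark}

\section{Return probabilities on flat tori}
\subsection{Preliminaries}

The material in this subsection is standard; compare \cite[Section 2]{RS}. We set $\det\{0\}:=1$. A sublattice $\Lambda'$ is \emph{primitive} if $\Lambda'=\Lambda\cap\spn\Lambda'$. In that case, $\Lambda/\Lambda'$ denotes the orthogonal projection of $\Lambda$ to $(\spn\Lambda')^\perp$. The sublattices of $\Lambda/\Lambda'$ are the projections of the lattices $\Lambda''$ with $\Lambda'\subset\Lambda''\subset\Lambda$, and
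\begin{equation}\label{eq:det}
\det(\Lambda''/\Lambda')=\det\Lambda''/\det\Lambda'\,.
\end{equation}
The determinant of a sublattice of rank $k$ is the length of a vector in the lattice $\bigwedge^k\Lambda$. Hence these determinants take only finitely many values below any given bound.

The \emph{Voronoi cell} $V$ of $\Lambda$ is the set of $x\in\spn\Lambda$ with $|x|=\dist(x,\Lambda)$. It is a symmetric convex body and, up to a null set, a fundamental domain. Let $I(\Lambda)$ be the average of $\dist(x,\Lambda)^2$ over a fundamental domain, or equivalently, the average of $|x|^2$ over $V$. Put $F_\Lambda(t):=\log\Theta_\Lambda(t)$. Both $I(\Lambda)$ and $F_\Lambda(t)$ are continuous in their arguments.

\begin{lemma}\label{lem:product}
If $\Lambda'\subset\Lambda$ is primitive, then
\[
F_\Lambda\le F_{\Lambda'}+F_{\Lambda/\Lambda'}\qquad\text{and}\qquad I(\Lambda)\le I(\Lambda')+I(\Lambda/\Lambda')\,.
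\]
\end{lemma}
\begin{proof}
By Poisson summation, the function $x\mapsto\sum_{w\in\Lambda'}e^{-\pi t|w+x|^2}$ on $\spn\Lambda'$ has positive Fourier coefficients, so it is largest at $x=0$. Summing over the cosets of $\Lambda'$ gives the first inequality. For the second, average $\dist(x,\Lambda)^2\le|x|^2$ over the product of the Voronoi cells of $\Lambda'$ and $\Lambda/\Lambda'$, which is a fundamental domain for $\Lambda$.
\end{proof}

Say that a stable lattice $\Lambda$ \emph{splits} if it has a primitive sublattice $\Lambda'\ne\{0\},\Lambda$ such that $\Lambda'$ and $\Lambda/\Lambda'$ are both stable.

\begin{lemma}\label{lem:stable}\leavevmode
\begin{enumerate}
\item[(i)] The stable lattices of rank $n$ in $\R^n$ form a compact set.
\item[(ii)] If every sublattice of $\Lambda$ has determinant at least $\det\Lambda$, then $\Lambda^*$ is sparse. In particular, the dual of a stable lattice is stable.
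\item[(iii)] If $\Lambda$ is stable and does not split, and $A$ is a symmetric operator of trace $0$ on its span, then $e^{sA}\Lambda$ is stable for all $s$ near $0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Stability is a closed condition, and the nonzero vectors of a stable lattice have length at least $1$. Thus (i) follows from Mahler's compactness criterion.

If $L\subset\Lambda^*$ is primitive, then $L^*=\Lambda/(\Lambda\cap L^\perp)$, so $\det L=\det(\Lambda\cap L^\perp)/\det\Lambda$. This gives (ii).

In a stable lattice, a sublattice of determinant $1$ is primitive and stable, and its quotient is stable by \eqref{eq:det}. So if $\Lambda$ does not split, there is $\eta>0$ such that all sublattices of rank strictly between $0$ and $n$ have determinant at least $1+\eta$. The map $e^{sA}$ multiplies these determinants by at least $e^{-n|s|\,\|A\|}$ and preserves those of rank $n$. This gives (iii).
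\end{proof}

Now let $\Lambda\subset\R^n$ have rank $n$. By Poisson summation, the heat kernel on $\T=\R^n/\Lambda^*$ is
\begin{equation}\label{eq:poisson}
p_t(x)=\frac{\det\Lambda^*}{t^{n/2}}\sum_{y\in\Lambda^*}e^{-\pi|x+y|^2/t}
=\sum_{w\in\Lambda}e^{-\pi t|w|^2}e^{2\pi i\langle w,x\rangle}\,.
\end{equation}
In particular, $0<p_t(x)\le p_t(o)=\Theta_\Lambda(t)$ and $\|p_t-1\|_\infty=\Theta_\Lambda(t)-1$.

Let $W$ be the random vector with $\P[W=w]=e^{-\pi t|w|^2}/\Theta_\Lambda(t)$ for $w\in\Lambda$, and define the quadratic form
\[
Q_t(x):=2\pi^2\,\E\bigl[\langle W,x\rangle^2\bigr]\,.
\]
Differentiating the theta series gives
\begin{equation}\label{eq:trace}
\tr Q_t=2\pi^2\,\E\bigl[|W|^2\bigr]=-2\pi F_\Lambda'(t)\,.
\end{equation}
The \emph{spectral embedding} of $\T$ sends $x$ to the random variable $e^{2\pi i\langle W,x\rangle}$, a unit vector in $L^2$. The inner product of the images of $x$ and $o$ is
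\begin{equation}\label{eq:linear}
\frac{p_t(x)}{p_t(o)}=\E\bigl[\cos2\pi\langle W,x\rangle\bigr]\ge1-Q_t(x)\,.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

The proof rests on three lemmas. The first bounds the return probability by means of the spectral embedding. In \cite{LOG,LPSZ}, the principle is that the embedding is nearly constant on a ball, so the volume of that ball limits the return probability. For us, \eqref{eq:linear} is not enough: when $t$ is of order $1$, it may say nothing beyond a bounded distance, whereas a ball of unit volume has radius of order $\sqrt n$. Commutativity allows us to replace $1-Q_t$ by $e^{-Q_t}$. The inequality \eqref{eq:doubling} responsible for this is due to Regev and Stephens-Davidowitz \cite{RSineq}. We include its proof, which is a duplication of variables in the manner of Ginibre \cite{Gin}.

\begin{lemma}\label{lem:return}
For all $x\in\R^n$, we have $p_t(x)\ge p_t(o)\,e^{-Q_t(x)}$. Consequently, if $X$ is uniform in the Voronoi cell of $\Lambda^*$, then
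\begin{equation}\label{eq:return}
F_\Lambda(t)\le\E\bigl[Q_t(X)\bigr]\,.
\end{equation}
\end{lemma}
\begin{proof}
For a coset $c\in\Lambda/2\Lambda$, let
\[
g_c(x):=\sum_{u\in c}e^{-\pi t|u|^2/2}e^{2\pi i\langle u,x\rangle}\,.
\]
This is real because $c=-c$. The map $(w,w')\mapsto(u,v):=(w+w',w-w')$ is a bijection from $\Lambda^2$ to the set of pairs in $\Lambda^2$ that are congruent modulo $2\Lambda$. It satisfies $|w|^2+|w'|^2=(|u|^2+|v|^2)/2$ and
$\langle w,x+y\rangle+\langle w',x-y\rangle=\langle u,x\rangle+\langle v,y\rangle$. Hence \eqref{eq:poisson} gives
\[
p_t(x+y)\,p_t(x-y)=\sum_c g_c(x)g_c(y)\,.
\]
Apply this to the pairs $(x,0)$, $(x,x)$ and $(0,0)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:doubling}
p_t(x)^4\le p_t(2x)\,p_t(o)^3\,.
\end{equation}
Iterating \eqref{eq:doubling} and then using \eqref{eq:linear}, we get for all large $j$ that
\[
\frac{p_t(x)}{p_t(o)}\ge\Bigl(\frac{p_t(2^{-j}x)}{p_t(o)}\Bigr)^{4^j}\ge\bigl(1-4^{-j}Q_t(x)\bigr)^{4^j}\,.
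\]
Letting $j\to\infty$ proves the first assertion. The image of $X$ in $\T$ is uniform, so Jensen's inequality yields
\[
1=\E[p_t(X)]\ge p_t(o)\,\E\bigl[e^{-Q_t(X)}\bigr]\ge p_t(o)\,e^{-\E[Q_t(X)]}\,.\qedhere
\]
\end{proof}

The second lemma is a diffusive estimate of Banaszczyk \cite{Ban}, which will take care of the early times.

\begin{lemma}\label{lem:diffusive}
We have $Q_t(x)\le\pi|x|^2/t$ for all $x$, and $-F'_\Lambda(t)\le n/(2t)$.
\end{lemma}
\begin{proof}
Pairing $y$ with $-y$ in \eqref{eq:poisson} shows that $p_t(x)\ge p_t(o)e^{-\pi|x|^2/t}$. Since $p_t(x)/p_t(o)=1-Q_t(x)+O(|x|^4)$ as $x\to0$, the first inequality follows. Its trace, combined with \eqref{eq:trace}, is the second.
\end{proof}

The third lemma is the uniform volume estimate: most of a stable torus lies within distance $O(\sqrt n\,)$ of $o$. We use the following form of the slicing theorem.

\begin{theorem}[Klartag and Lehec \cite{KL}]\label{thm:slicing}
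There is a universal $\kappa<\infty$ such that if a symmetric convex body in $\R^n$ has volume $1$ and its uniform measure has covariance matrix $\sigma^2\mathrm{Id}$, then $\sigma^2\le\kappa$.
\end{theorem}

That the slicing conjecture would imply the next lemma was shown in \cite[Section 6]{RS}. We repeat the short argument.

\begin{lemma}\label{lem:volume}
Every stable lattice $\Lambda$ of rank $n$ satisfies $I(\Lambda)\le\kappa n$.
\end{lemma}
\begin{proof}
We use induction on $n$. By Lemma~\ref{lem:stable}(i), we may suppose that $\Lambda$ maximizes $I$ among stable lattices of rank $n$. If $\Lambda$ splits, which is impossible when $n=1$, apply Lemma~\ref{lem:product} and the induction hypothesis.

Otherwise, let $V$ be the Voronoi cell of $\Lambda$, which has volume $1$, and let $A$ be symmetric of trace $0$. By Lemma~\ref{lem:stable}(iii), the function
\[
s\mapsto I(e^{sA}\Lambda)=\int_V\min_{w\in\Lambda}\bigl|e^{sA}(x-w)\bigr|^2\,dx
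\]
has a local maximum at $0$. For $x$ in the interior of $V$ and $s$ small enough, the minimum is attained at $w=0$, so the integrand has derivative $2\langle Ax,x\rangle$ at $s=0$. The integrand always lies between $e^{-2|s|\,\|A\|}|x|^2$ and $e^{2|s|\,\|A\|}|x|^2$, so dominated convergence gives $\int_V\langle Ax,x\rangle\,dx=0$. As $A$ is arbitrary, the covariance matrix of $V$ is scalar, and Theorem~\ref{thm:slicing} applies.
\end{proof}

Set $\beta:=2\pi\kappa$.

\begin{corollary}\label{cor:ode}
If $\Lambda$ is stable of rank $n$, then $F_\Lambda(\beta)\le n/2$. Moreover, at every $t$ for which $Q_t(x)$ is a multiple of $|x|^2$,
\begin{equation}\label{eq:ode}
F_\Lambda(t)\le-\beta F_\Lambda'(t)\,.
\end{equation}
\end{corollary}
\begin{proof}
Since $\Lambda^*$ is stable, the vector $X$ in \eqref{eq:return} satisfies $\E[|X|^2]=I(\Lambda^*)\le\kappa n$. Lemma~\ref{lem:diffusive} then gives $F_\Lambda(\beta)\le\pi\kappa n/\beta=n/2$. If $Q_t(x)=(\tr Q_t)|x|^2/n$, then \eqref{eq:return} gives $F_\Lambda(t)\le\kappa\tr Q_t$, which is \eqref{eq:ode} by \eqref{eq:trace}.
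\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We divide time at $\beta$ and show that every sparse lattice of rank $n$ satisfies
\begin{align}
F_\Lambda(t)&\le\frac n2\,e^{1-t/\beta}&&\text{for }t\ge\beta\,,\label{eq:late}\\
F_\Lambda(t)&\le\frac n2\,\log(e\beta/t)&&\text{for }t\le\beta\,.\label{eq:early}
\end{align}
The bound \eqref{eq:early} follows from the case $t=\beta$ of \eqref{eq:late} by integrating the second inequality of Lemma~\ref{lem:diffusive}. We prove \eqref{eq:late} by induction, assuming it for all ranks less than $n$.

Consider stable lattices first. Fix $T>\beta$ and $0<a<1/\beta$. The function
\[
\Psi(\Lambda,t):=e^{a(t-\beta)}F_\Lambda(t)
\]
attains its maximum over stable $\Lambda\subset\R^n$ of rank $n$ and $t\in[\beta,T]$. Suppose that this maximum exceeds $n/2$, and let $(\Lambda,t)$ attain it. By Corollary~\ref{cor:ode}, $t>\beta$. Also, $\Lambda$ does not split: if it did, Lemma~\ref{lem:product} and the induction hypothesis would give \eqref{eq:late} for $\Lambda$, and thus $\Psi(\Lambda,t)\le n/2$.

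By Lemma~\ref{lem:stable}(iii), for every symmetric $A$ of trace $0$ we therefore have
\[
0=\frac{d}{ds}\Big|_{s=0}F_{e^{sA}\Lambda}(t)=-2\pi t\,\E\bigl[\langle AW,W\rangle\bigr]\,.
\]
So $Q_t(x)$ is a multiple of $|x|^2$, and \eqref{eq:ode} holds at this pair $(\Lambda,t)$. It follows that
\[
\partial_t\Psi(\Lambda,t)=e^{a(t-\beta)}\bigl(aF_\Lambda(t)+F'_\Lambda(t)\bigr)\le(a-1/\beta)\,\Psi(\Lambda,t)<0\,.
\]
Since $t>\beta$, decreasing $t$ slightly increases $\Psi$, a contradiction. Hence $\Psi\le n/2$. Letting $T\to\infty$ and $a\to1/\beta$ proves \eqref{eq:late} for stable lattices of rank $n$.

Now let $\Lambda$ be sparse of rank $n$. Shrinking a lattice increases its theta function, so we may shrink $\Lambda$ until it is still sparse but has a nonzero sublattice $\Lambda'$ of determinant $1$. Then $\Lambda'$ is primitive and stable. If $\Lambda'=\Lambda$, we are in the case just treated. Otherwise $\Lambda/\Lambda'$ is sparse by \eqref{eq:det}, and we apply Lemma~\ref{lem:product} and the induction hypothesis. This completes the proof of \eqref{eq:late}.

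We deduce \eqref{eq:main} with $C:=\pi\beta$. Note that $F_{\Z^n}=nF_\Z$. If $\pi t\le1$, then \eqref{eq:early} gives
\[
F_\Lambda(Ct)\le\frac n2\log\frac{e}{\pi t}\le\frac n2\log\frac1t\le nF_\Z(t)\,,
\]
because $\Theta_\Z(t)=t^{-1/2}\Theta_\Z(1/t)\ge t^{-1/2}$. If $\pi t\ge1$, put $z:=e^{-\pi t}\le1/e$. The inequality $ez/2\le\log(1+2z)$ holds at $z=0$ and at $z=1/e$, and so in between by concavity. Thus \eqref{eq:late} gives
\[
F_\Lambda(Ct)\le nez/2\le n\log(1+2z)\le nF_\Z(t)\,.
\]
Finally, for $s^2:=\beta(1+\log2n)$, the bound \eqref{eq:late} gives $\Theta_\Lambda(s^2)\le e^{1/4}<3/2$.
\end{proof}

\begin{remark}\label{rmk:constant}
The proof gives $C=2\pi^2\kappa$ in \eqref{eq:main} for any $\kappa$ for which Lemma~\ref{lem:volume} holds. If $\Z^n$ maximizes $I$ among stable lattices for every $n$, then one may take $\kappa=1/12$ and $C=\pi^2/6$.
\end{remark}

\subsection{Lattice points and mixing times}

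\begin{proof}[Proof of Corollary~\ref{cor:count}]
For every $t>0$, we have $\log N_\Lambda(r)\le\pi tr^2+F_\Lambda(t)$. If $r^2\le n$, take $t:=\beta\bigl(1+\log(n/r^2)\bigr)$, for which \eqref{eq:late} gives $F_\Lambda(t)\le r^2/2$. If $r^2\ge n$, take $t:=\beta n/r^2$, for which \eqref{eq:early} gives $F_\Lambda(t)\le(n/2)\log(er^2/n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
The lower bound is classical. If $\Lambda'$ has rank $k$ and span $U$, then by averaging, some translate of $\frac12(K\cap U)$ contains at least $2^{-k}\vol(K\cap U)/\det\Lambda'$ points of $\Lambda'$. Their differences lie in $K$.

For the upper bound, we use Milman's theorem \cite{Mil} (see \cite[Chapter 7]{Pis}): there is a centered ellipsoid $\mathcal E$ such that each of $K$ and $\mathcal E$ is covered by $C^n$ translates of the other. The statement is invariant under linear maps, so we may take $\mathcal E$ to be the ball of radius $\sqrt n$. A translate of $\mathcal E$ contains at most $|\Lambda\cap2\mathcal E|$ lattice points, whence
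\begin{equation}\label{eq:cover}
|\Lambda\cap K|\le C^n|\Lambda\cap2\mathcal E|\le C^ne^{4\pi n}\,\Theta_\Lambda(1)\,.
\end{equation}

Let $\Lambda'$ have the least determinant among all sublattices, including $\{0\}$. It is primitive, $\Lambda/\Lambda'$ is sparse by \eqref{eq:det}, and $(\Lambda')^*$ is sparse by Lemma~\ref{lem:stable}(ii). Poisson summation gives $\Theta_{\Lambda'}(1)=\Theta_{(\Lambda')^*}(1)/\det\Lambda'$. So Lemma~\ref{lem:product}, \eqref{eq:late} and \eqref{eq:early} show that $\Theta_\Lambda(1)\le e^{O(n)}/\det\Lambda'$.

Let $U:=\spn\Lambda'$. By the Brunn--Minkowski inequality, no translate of $K$ meets $U$ in a larger volume than $K$ does. Since $\mathcal E\cap U$ contains a unit cube, we get $1\le\vol(\mathcal E\cap U)\le C^n\vol(K\cap U)$. Thus $\Theta_\Lambda(1)\le e^{O(n)}\mu$, and \eqref{eq:cover} finishes the proof.
\end{proof}

In the next two proofs, we use that a ball of radius $\sqrt{ku}$ in $\R^k$ has volume at most $(2\pi eu)^{k/2}$.

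\begin{proof}[Proof of Corollary~\ref{cor:mixing}]
The middle inequality is clear, and the last is Theorem~\ref{thm:main} for the sparse lattice $\Lambda/\delta$. The first is a volume comparison, as in \cite{DR}. Let $\Lambda'$ have rank $k\ge1$ and determinant $\delta^k$. Orthogonal projection maps $\T$ onto the torus $\spn\Lambda'/(\Lambda')^*$, of volume $\delta^{-k}$, and takes uniform measure to uniform measure. By Markov's inequality, the image of $B_t$ lies within distance $\sqrt{kt}$ of the origin with probability at least $1-1/(2\pi)>3/4$. If $t\le1/(32\pi e\delta^2)$, this set has uniform measure at most $1/4$, so $\|p_t-1\|_1\ge1$.
\end{proof}

\section{Escape from balls}

On tori, we bound the probability of lying in a ball by its volume times the return probability, as in \cite{LPSZ}.

\begin{proof}[Proof of Corollary~\ref{cor:escape}]
Let $X$ be uniform in $\T$. For every $x\in\T$, Lemma~\ref{lem:volume} applied to $\Lambda^*$ gives
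\[
\dist(o,x)\le\E[\dist(o,X)]+\E[\dist(X,x)]\le2\sqrt{\kappa n}\,.
\]
Put $u:=\min\{t,1\}$. By \eqref{eq:late} and \eqref{eq:early}, $p_t\le\Theta_\Lambda(u)\le(e\max\{\beta,1\}/u)^{n/2}$. The torus has volume $1$, and the ball in question has volume at most $(2\pi e\epsilon^2u)^{n/2}$. Multiply these two bounds.
\end{proof}

For Theorem~\ref{thm:cayley}, we permute a set that is arranged in levels of rapidly increasing size. Hermon and Kozma \cite{HK} used permutation groups to turn non-transitive examples into Cayley graphs of large degree. Paths with rapidly varying weights appear in the lower bound of \cite{ACP} for nearest-neighbor search in $\ell^\infty$.

Fix $M$ and $\epsilon\in(0,1)$. Choose an odd integer $R\ge6M/\epsilon$, put $m:=MR+1$, and let $N$ be a large integer depending on these. Put $n_j:=N^{3^j}$ for $0\le j\le m$. Let $\Omega$ be the disjoint union of \emph{levels} $\Omega_1,\dots,\Omega_m$ with $|\Omega_j|=n_j$, and let $H:=\prod_j\Sym(\Omega_j)$.

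The \emph{reach} of a permutation of $\Omega$ is the largest amount by which it changes the level of a point. A transposition has \emph{type} $(i,j)$, where $i<j$, if it exchanges a \emph{lower endpoint} in $\Omega_i$ with an \emph{upper endpoint} in $\Omega_j$. An involution has at most $n_1+\dots+n_{j-1}\le2n_{j-1}$ upper endpoints in $\Omega_j$. Since $n_j=n_{j-1}^3$, this leaves room for all the choices below when $N$ is large.

Fix subsets $P_j\subset\Omega_j$ of size $n_{j-1}$, and define three involutions.
\begin{itemize}
\item For $e\in\{0,1\}$, let $a_e$ exchange $\Omega_i$ with $P_{i+1}$ for every $i<m$ with $i\equiv e\pmod 2$, and fix all other points.
\item Let $b$ consist of $n_{i-1}$ transpositions of type $(i,j)$ for every $i<j\le\min\{i+R,m\}$, all disjoint. It moves at most $2Rn_{j-1}$ points of $\Omega_j$.
\end{itemize}
Let $G$ be the Cayley graph of $\Sym(\Omega)$ with generators $(H\setminus\{1\})\cup\{a_0,a_1,b\}$. It has degree $d=|H|+2$ and is connected by the next lemma. Every generator has reach at most $R$, so the diameter is at least $(m-1)/R=M$.

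\begin{lemma}\label{lem:words}
There is a universal $r_0$ such that every permutation of reach at most $2R$ has word length at most $r_0$.
\end{lemma}
\begin{proof}
We first bound the length of an involution $\sigma$ of reach at most $kR$ by a number $c_k$ that depends only on $k$.

Suppose that $\sigma$ has reach at most $R$ and at most $n_{i-1}$ transpositions of each type $(i,j)$. For each type, select as many transpositions of $b$ as $\sigma$ has. Let $h\in H$ exchange their upper endpoints with distinct points of the same levels that are fixed by $b$. Then $bhb$ has the same number of transpositions of each type as $\sigma$. Hence $\sigma\in H\,bhb\,H$, and $\sigma$ has length at most $5$.

Any involution can be written as $h\sigma_0\sigma_1$, where $h\in H$ and $\sigma_e$ consists of its transpositions of the types $(i,j)$ with $i\equiv e\pmod2$. In a level of the other parity, $\sigma_e$ moves only upper endpoints.

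Let $k=1$. After conjugating $\sigma_e$ by an element of $H$, we may assume that it fixes $P_j$ pointwise whenever $j\not\equiv e$. Conjugation by $a_e$ then raises each lower endpoint by one level, and each upper endpoint by zero or one. The result has reach at most $R$ and at most $n_i$ lower endpoints in $\Omega_{i+1}$, so it has length at most $5$. Thus $\sigma_e$ has length at most $9$, and we may take $c_1:=19$.

Next, let $\sigma$ have reach at most $(k+1)R$, where $k\ge1$. For each transposition of $\sigma_e$ of a type $(i,j)$ with $j>i+R$, choose a different point of $\Omega_{i+R}$ fixed by $\sigma_e$. This is possible because $i+R\not\equiv e$. Let $\tau$ exchange the lower endpoints of these transpositions with the chosen points. Then $\tau$ has reach at most $R$, and $\tau\sigma_e\tau$ has reach at most $kR$. So we may take $c_{k+1}:=1+2(c_k+2c_1)$.

Finally, let $g$ be any permutation of reach at most $2R$. Group the levels into consecutive blocks of $4R$, the last possibly shorter. Across each boundary between blocks, $g$ carries as many points up as down, and no point crosses two boundaries. Pair the upward and downward points at each boundary, and let $\tau$ exchange the members of each pair. Then $\tau$ has reach less than $4R$, and $g\tau$ preserves every block. Each permutation of a block is a product of two involutions of that block. Hence $g$ is a product of three involutions of reach at most $4R$, and $r_0:=3c_4$ works.
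\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
Reach is invariant under inversion, so we study $S_t^{-1}=\xi_t\cdots\xi_1$, where the $\xi_s$ are independent uniform generators. Call a step \emph{special} if it is $a_0$, $a_1$ or $b$, and let $J$ be the number of special steps among the first $Md$. Then $J$ is binomial with mean $3M$, so $\P[J>R]\le\epsilon/2$. The probability that two consecutive steps in this period are special is at most $9M/d$.

Condition on the times and values of the special steps, and suppose that $J\le R$ and that no two of them are consecutive. The other steps are independent and uniform on $H\setminus\{1\}$. Consider two steps equal to $b$, and let $g$ be the product of the steps strictly between them. Its first and last factors, which may coincide, are uniform on $H\setminus\{1\}$. Conditioning on all factors but one of these two, we get
\[
\P[g\omega=\omega']\le\frac{2}{\max\{n_j,n_{j'}\}}\qquad(\omega\in\Omega_j,\ \omega'\in\Omega_{j'})\,.
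\]
Let $A_i$ be the set of endpoints of those transpositions of $b$ whose lower endpoint is in $\Omega_i$. Then $|A_i|\le2Rn_{i-1}$, and $A_i$ lies in the levels $i$ and above. If the trajectory of some point is moved by both of our two steps, then $gA_i$ meets $A_k$ for some $i,k$. This has probability at most
\[
\sum_{i,k}\frac{8R^2n_{i-1}n_{k-1}}{n_{\max\{i,k\}}}\le\frac{8R^2m^2}{N}\,.
\]
There are at most $R^2$ pairs of steps to consider.

Therefore, if $N$ is large enough, then with probability at least $1-\epsilon$ we have $J\le R$ and no trajectory is moved by $b$ twice up to time $Md$. On this event, a point changes level by at most $R$ through $b$ and by at most $R$ through $a_0$ and $a_1$. By Lemma~\ref{lem:words}, $\dist(o,S_t)\le r_0$ for all $t\le Md$.

Since $H$ is a subgroup, we always have $\dist(o,S_t)\le2J+1$ for $t\le Md$. The Cauchy--Schwarz inequality now gives
\[
\E\bigl[\dist(o,S_t)^2\bigr]\le r_0^2+\sqrt{\epsilon\,\E\bigl[(2J+1)^4\bigr]}\,.
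\]
The fourth moment is bounded in terms of $M$ alone, so the last term is at most $1$ when $\epsilon$ is small enough.
\end{proof}

\end{document}
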